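\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{T_{\mathsf{mix}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\one}[1]{\mathbf{1}[#1]}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\anorm}[1]{\Vert #1\Vert_{*}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
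\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sd}{\mathbin{\oplus}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Osc}{Osc}

\title{Rapid Mixing on All Graphs with $(1+o(1))\Delta$ Colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for rapid mixing of the hard-core model in terms of densities instead of fugacities: it suffices that every closed neighbourhood contains on average at most $1-\delta$ occupied vertices.

As an application, we show that Glauber dynamics for proper $q$-colourings has spectral gap $\Omega_\delta(1/n)$ on \emph{every} $n$-vertex graph of sufficiently large maximum degree $\Delta$, provided $q\ge(1+\delta)\Delta$. Here $\delta>0$ is any constant, and may even be as small as $\exp(-c\sqrt{\log\Delta})$. This proves the asymptotic form of the conjecture that $\Delta+2$ colours suffice. It improves the bound $(1.763\ldots+\delta)\Delta$ of Feng, Guo, Yin and Zhang for triangle-free graphs, and the recent bound $(1+1/\e+\delta)\Delta$ of Yang for general graphs. Our main tool is a Markov chain that simultaneously swaps all tree-shaped Kempe components below a random size.
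\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most $\Delta$, and let $\mu$ be the uniform distribution over its proper $q$-colourings. The \emph{Glauber dynamics} for $\mu$ repeats the following step:
\begin{enumerate}
\item select a uniformly random vertex $v$;
\item give $v$ a uniformly random colour among those that none of its neighbours has.
\end{enumerate}
Its \emph{mixing time} $\tmix(\eps)$ is the number of steps needed, from the worst initial state, to come within total variation distance $\eps$ of $\mu$. The chain converges to $\mu$ whenever $q\ge\Delta+2$, and a conjecture going back to Jerrum~\cite{Jer95} asserts that the mixing time is polynomial in this whole range. In this paper we prove rapid mixing on all graphs for $q\ge(1+o(1))\Delta$.

Feng, Guo, Yin and Zhang~\cite{FGYZ20} and, independently, Chen, Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{CGSV21} attacked this problem by extending spectral independence~\cite{ALO20} to non-Boolean domains. They obtained rapid mixing on triangle-free graphs for $q\ge(\alpha^*+\delta)\Delta$, where $\alpha^*\approx1.763$ solves $x^x=\e$. The analysis in~\cite{FGYZ20} requires that, under every pinning, each vertex takes each colour with probability below the reciprocal of its degree. An example in the same paper shows that this fails for list colourings below $\alpha^*\Delta$, even on a star. On the other hand, such a bound holds trivially \emph{on average over the colours}: the at most $\Delta+1$ vertices of a closed neighbourhood are shared among $q$ colour classes. We show that the averaged bound is enough.

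The link is provided by the hard-core model. Given \emph{fugacities} $\lambda\in\mathbb{R}_{\ge0}^V$, this is the distribution $\nu_\lambda(I)\propto\prod_{v\in I}\lambda_v$ over the independent sets $I$ of $G$. Yang~\cite{Yan26} recently observed that every colour class of a random colouring is a hard-core sample with random fugacities of size at most about $1/(q-\Delta)$. The worst-case uniqueness threshold of the hard-core model is about $\e/\Delta$~\cite{Wei06,CFYZ21}, and this led him to the bound $(1+1/\e+\delta)\Delta$. With fewer colours the fugacities can exceed that threshold, so a different criterion is needed.

For $W\subseteq V$, let $\lambda_W$ agree with $\lambda$ on $W$ and vanish elsewhere. We write $N(x)$ and $N[x]$ for the open and closed neighbourhoods of $x$.

\begin{definition}[Reservoir]\label{def:reservoir}
Let $0<\delta\le1$. A \emph{$\delta$-reservoir} for $\lambda$ is a family of weights $m(W)\ge0$, indexed by the subsets $W\subseteq V$, such that for every $x\in V$,
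\[
m_x\triangleq\sum_{W\ni x}m(W)\le1
\qquad\text{and}\qquad
\sum_{W}m(W)\,\E_{I\sim\nu_{\lambda_W}}|I\cap N[x]|\le m_x-\delta .
\]
\end{definition}

Our first theorem turns a reservoir into a Poincar\'e inequality for the Dirichlet form
\[
\cH_\lambda(f)\triangleq\E_{J\sim\nu_\lambda}\sum_{x\in J}\bigl(f(J)-f(J\setminus\{x\})\bigr)^2 .
\]

\begin{theorem}\label{thm:hardcore}
There is an absolute constant $C_0>0$ with the following property. Put $\kappa(\delta)\triangleq\exp(-C_0\log^2(2/\delta))$. If $\lambda$ has a $\delta$-reservoir, then for all $\lambda'$ with $0\le\lambda'\le\lambda$ and all functions $f$,
\[
\kappa(\delta)\,\Var_{\nu_{\lambda'}}(f)\le\cH_{\lambda'}(f).
\]
\end{theorem}

Neither the degrees nor the local structure of $G$ appear in this statement. Placing unit weight on $W=V$ gives a condition that involves only the marginals of a single distribution.

\begin{corollary}\label{cor:density}
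If $\sum_{u\in N[x]}\Prb_{I\sim\nu_\lambda}[u\in I]\le1-\delta$ for every $x\in V$, then $\kappa(\delta)\Var_{\nu_\lambda}(f)\le\cH_\lambda(f)$ for all $f$.
\end{corollary}

\subsection{Application to proper colourings}

The colour classes of a random colouring supply a reservoir as soon as $q$ exceeds $\Delta$ by a small fraction. This leads to our main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $0<\delta\le1$ and $K_\delta\triangleq\exp(C\log^2(2/\delta))$. For every $\Delta\ge K_\delta$, every $n$-vertex graph of maximum degree at most $\Delta$ and every $q\ge(1+\delta)\Delta$, the Glauber dynamics for proper $q$-colourings has spectral gap at least $1/(K_\delta n)$, and
\[
\tmix(\eps)\le K_\delta\, n\Bigl(n\log q+\log\frac1\eps\Bigr).
\]
In particular, for an absolute constant $c>0$ and all large $\Delta$, the chain is rapidly mixing whenever
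\[
q\ge\Delta+2\Delta\exp\bigl(-c\sqrt{\log\Delta}\bigr).
\]
\end{theorem}

The proof covers list colourings as well (Theorem~\ref{thm:list}), and hence all pinnings. As in~\cite{AJKPV24,Yan26}, testing the Poincar\'e inequality on additive functions then shows that $\mu$ is $K_\delta$-spectrally independent in the sense of~\cite{CGSV21,CLV21}. Chen, Liu and Vigoda~\cite{CLV21} proved $O(n\log n)$ mixing for bounded-degree spin systems that, under all pinnings, are spectrally independent, are connected under single-site moves, and have their positive marginals bounded below. So for fixed $\Delta$ and $q$ in the range of Theorem~\ref{thm:main}, the mixing time is $O_{\Delta,q}(n\log n)$.

Table~\ref{table} compares Theorem~\ref{thm:main} with the closest earlier results. On general graphs, coupling arguments gave $q>2\Delta$~\cite{Jer95,SS97}, then $11\Delta/6$~\cite{Vig00}, and later slightly smaller constants~\cite{CDMPP19,CV25}. Bochner-type inequalities recently brought the constant down to $1.7408$~\cite{LO26} and to $1+1/\e\approx1.368$~\cite{Yan26}. To our knowledge, the latter was the best bound even for triangle-free graphs. The constant $1$ had been reached under structural assumptions, such as girth at least five~\cite{CL26} (see also~\cite{CLMM23,JMV26}) or being a line graph~\cite{WZZ24,Haq26}.

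\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Regime & Girth & Other requirement & Mixing time\\
\hline
\cite{FGYZ20} & $q\ge(\alpha^*+\delta)\Delta$ & $\ge4$ & -- & $n^{2+O(1/\delta)}\log q$\\
\hline
\cite{CF25} & $q\ge(\alpha^*+\delta)\Delta$ & $\ge4$ & -- & $O_\delta(n^2\log q)$\\
\hline
\cite{CLMM23} & $q\ge\Delta+3$ & $\ge g_0(\Delta)$ & -- & $O_\Delta(n\log n)$\\
\hline
\cite{CL26} & $q\ge(1+\delta)\Delta$ & $\ge5$ & $\Delta\ge\Delta_0(\delta)$ & $O_\delta(n^2\log q)$\\
\hline
\cite{LO26} & $q\ge(1.7408+\delta)\Delta$ & any & $\Delta\ge\Delta_0(\delta)$ & $O_\delta(n^2\log q)$\\
\hline
\cite{Yan26} & $q\ge(1+1/\e+\delta)\Delta$ & any & $\Delta\ge\Delta_0(\delta)$ & $O_\delta(n^2\log q)$\\
\hline
This work & $q\ge(1+\delta)\Delta$ & any & $\Delta\ge\Delta_0(\delta)$ & $O_\delta(n^2\log q)$\\
\hline
\end{tabular}
\vspace{3pt}
\caption{Bounds for the Glauber dynamics on proper $q$-colourings.}\label{table}
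\end{table}

Several ingredients of the proof are borrowed. The hidden hard-core models (Lemma~\ref{lem:hidden}), and the plan of proving a Bochner inequality one colour at a time, are due to Yang~\cite{Yan26}. Two-vertex computations like ours appear in~\cite{Haq26,LO26,Yan26}. Exchanging components between two independent samples goes back to van den Berg and Steif~\cite{BS94}, and flipping Kempe components with size-dependent probabilities is the idea of Vigoda~\cite{Vig00}. What we add is Theorem~\ref{thm:hardcore}, with the correlated swaps behind it, and an induction that makes it applicable to colourings.

Our result does not settle the conjecture itself. It says nothing for small $\Delta$, where the earlier bounds remain the best, and it needs $q-\Delta$ to grow with $\Delta$. We return to this in Section~\ref{sec:tight}.

\section{Preliminaries}

Sums over $u\sim v$ (adjacent) or $u\ne v$ run over ordered pairs. We write $\sd$ for symmetric difference. The constants in $O(\cdot)$ are absolute.

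\subsection{Markov chains and coupling}

We use two standard facts. The second combines path coupling~\cite{BD97} with \cite[Theorem~13.1]{LP17}.

\begin{proposition}[{\cite[Theorem~12.4]{LP17}}]\label{prop:mixing}
A chain that is reversible with respect to $\pi$, has non-negative eigenvalues and has spectral gap at least $\eta>0$ satisfies $\tmix(\eps)\le\eta^{-1}\log\frac1{\eps\pi_{\min}}$.
\end{proposition}

\begin{proposition}\label{prop:coupling}
Let $T$ be a chain on a downward closed family of sets, reversible with respect to $\pi$. Suppose that any two states $J$ and $J\cup\{x\}$ can be coupled for one step so that their expected Hamming distance is at most $1-\eta$. Then $\eta\Var_\pi(f)\le\frac12\E(f(J)-f(J'))^2$ for all $f$, where $J\sim\pi$ and $J'\sim T(J,\cdot)$.
\end{proposition}

\subsection{The hard-core model}

A vertex $v$ is \emph{free} in $J$ if $\lambda_v>0$ and $J\cap N[v]=\emptyset$. If $\lambda_v>0$ and $J\cap N(v)=\emptyset$, put $\nabla_v\Phi(J)\triangleq\Phi(J\cup\{v\})-\Phi(J\setminus\{v\})$. Since adding a free vertex $v$ multiplies the probability by $\lambda_v$,
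\[
\cH_\lambda(\Phi)=\E\sum_{v\text{ free}}\lambda_v(\nabla_v\Phi)^2 .
\]
The next inequality comes from the Bochner identity for birth-and-death dynamics; see~\cite{BCDP06}.

\begin{proposition}\label{prop:bochner}
If $\kappa\Var_{\nu_\lambda}(f)\le\cH_\lambda(f)$ for all $f$, then for all $\Phi$,
\[
\kappa\cH_\lambda(\Phi)\le
\E\Biggl[\sum_{v}\lambda_v(1+\lambda_v)(\nabla_v\Phi)^2
+\sum_{u\sim v}\lambda_u\lambda_v\nabla_u\Phi\,\nabla_v\Phi
+\sum_{u\ne v,\ u\not\sim v}\lambda_u\lambda_v(\nabla_u\nabla_v\Phi)^2\Biggr],
\]
where all sums are restricted to free vertices.
\end{proposition}

\begin{proof}
Let $\cG_v\Phi(J)=(\one{v\in J}-\lambda_v\one{v\text{ is free}})\nabla_v\Phi(J)$ and $\cG=\sum_v\cG_v$. The operator $\cG$ is self-adjoint and $\ip{\Phi}{\cG\Phi}=\cH_\lambda(\Phi)$, so $\kappa\cH_\lambda(\Phi)\le\norm{\cG\Phi}^2=\sum_{u,v}\ip{\cG_u\Phi}{\cG_v\Phi}$ by the spectral theorem. For $u=v$, grouping the states $J$ and $J\cup\{v\}$ gives the first sum. For $u\sim v$, the product $\cG_u\Phi\cdot\cG_v\Phi$ vanishes unless both vertices are free, which gives the second. For the remaining pairs, group the four states obtained by adding a subset of $\{u,v\}$ to a state in which both are free. This gives the third sum.
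\end{proof}

We also need the thinning operation that underlies the field dynamics of~\cite{CFYZ21}.

\begin{proposition}\label{prop:thin}
Let $0\le\lambda'\le\lambda$ and $I\sim\nu_\lambda$. Form $B\subseteq I$ by including each $v\in I$ independently with probability $1-\lambda'_v/\lambda_v$. Conditional on $B$, the set $I\setminus B$ is a hard-core sample with fugacities $\lambda'_{V\setminus N[B]}$.
\end{proposition}

\begin{proof}
For disjoint sets $B,J$ whose union is independent, the probability of $(B,I\setminus B)=(B,J)$ is proportional to $\prod_{v\in B}(\lambda_v-\lambda'_v)\prod_{v\in J}\lambda'_v$.
\end{proof}

We call this \emph{thinning $I$ to $\lambda'$}, and call $B$ the \emph{frozen set}. For every $W\subseteq V$ and $x\in V$,
\begin{equation}\label{eq:thin}
\one{x\in W\setminus N[B]}-|(I\setminus B)\cap N[x]|\ \ge\ \one{x\in W}-|I\cap N[x]| ,
\end{equation}
because $x\in N[B]$ implies $|B\cap N[x]|\ge1$.

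\subsection{List colourings}

A \emph{$(q,k)$-instance} is a graph $G$ with colour lists satisfying
\[
\deg(v)+k\le|L(v)|\le q\qquad\text{for all }v\in V.
\]
All degrees are then at most $q$. Deleting a vertex yields another $(q,k)$-instance. So does \emph{pinning} a vertex to a colour, that is, deleting the vertex and removing that colour from the lists of its neighbours.

Let $\Omega$ be the set of proper list colourings and $\mu$ the uniform distribution over $\Omega$. Norms and inner products of functions on $\Omega$ are those of $L^2(\mu)$. Let $A_v(\sigma)\subseteq L(v)$ consist of the colours that no neighbour of $v$ has, and let $a_v(\sigma)=|A_v(\sigma)|\in[k,q]$. Write $\sigma^{v\gets c}$ for $\sigma$ with $v$ recoloured $c$. The update at $v$ is the orthogonal projection
\[
P_vF(\sigma)=\frac1{a_v(\sigma)}\sum_{c\in A_v(\sigma)}F(\sigma^{v\gets c})
\]
onto the functions that do not depend on $\sigma_v$. Put
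\[
D_v\triangleq\mathrm{Id}-P_v,\qquad \cL\triangleq\sum_vD_v,\qquad \cE(F)\triangleq\ip F{\cL F}=\sum_v\norm{D_vF}^2 .
\]
The Glauber dynamics has transition matrix $\mathrm{Id}-\cL/n$, which is positive semi-definite. We say that the instance \emph{has gap $\gamma$} if $\gamma\Var_\mu(F)\le\cE(F)$ for all $F$. Finally, $\osc_v(F)$ is the largest change in $F$ between two colourings that differ only at $v$, and $\Osc(F)\triangleq\sum_v\osc_v(F)^2$.

\section{Proof overview}

We derive Theorem~\ref{thm:main} from a statement about list colourings, which is suited to induction.

\begin{theorem}\label{thm:list}
There is an absolute constant $C_1$ such that, if $0<\delta\le1$ and $\log q\ge C_1\log^2(2/\delta)$, then every $(q,\delta q)$-instance has gap $\exp(-C_1\log^2(2/\delta))$.
\end{theorem}

Except in Section~\ref{sec:hardcore}, which is independent of the rest, we fix such $q$ and $\delta$ and write
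\[
k\triangleq\delta q,\qquad \kappa\triangleq\kappa(\delta/2),\qquad \gamma\triangleq\kappa^2/20 .
\]
Taking $C_1$ large ensures that $\gamma\ge\exp(-C_1\log^2(2/\delta))$, that $q$ exceeds any prescribed absolute constant, and that
\begin{equation}\label{eq:param}
\delta\ge q^{-0.01},\qquad\kappa\ge q^{-0.01}.
\end{equation}
We show that every $(q,k)$-instance has gap $\gamma$, by induction on the number of vertices. The empty instance is trivial. So we fix a $(q,k)$-instance with $n\ge1$ vertices and assume the following.

\begin{condition}[Induction hypothesis]\label{cond:IH}
Every $(q,k)$-instance with fewer than $n$ vertices has gap $\gamma$.
\end{condition}

\subsection{A Bochner inequality with a defect}

The induction hypothesis yields a crude gap for the current instance, and shows that the number of available colours at each vertex is concentrated.

\begin{lemma}\label{lem:apriori}
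Under Condition~\ref{cond:IH}:
\begin{enumerate}
\item[(a)] the instance has gap $q^{-5}$;
\item[(b)] for each $v$ there is $\bar a_v\in[k,q]$ with $\Prb_\mu\bigl[|a_v-\bar a_v|>q^{3/4}\bigr]\le\exp(-q^{1/5})$.
\end{enumerate}
\end{lemma}

By (b), all colour classes are close to hard-core samples with the same deterministic fugacities, approximately $1/\bar a_v$. Together they form a reservoir for these fugacities, so Theorem~\ref{thm:hardcore} applies to each of them. Adding up the resulting inequalities over the colours gives the next lemma. Its last term accounts for the rare colourings in which some $a_v$ is atypical.

\begin{lemma}\label{lem:defect}
Under Condition~\ref{cond:IH}, every $F\colon\Omega\to\mathbb{R}$ satisfies
\[
\frac\kappa2\,\cE(F)\le\norm{\cL F}^2+\exp(-q^{1/6})\Osc(F).
\]
\end{lemma}

Both lemmas are proved in Section~\ref{sec:hidden}.

\subsection{Analysis of additive functions}

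Without the last term, Lemma~\ref{lem:defect} would give the gap directly. For a general $F$ that term need not be small. It is negligible, however, when $F$ is obtained by running the dynamics on an additive function for a moderate time. In Section~\ref{sec:additive} we use this to prove the following bound. Note that $\cL$ is invertible on functions of mean zero by Lemma~\ref{lem:apriori}(a).

\begin{lemma}\label{lem:additive}
Under Condition~\ref{cond:IH}, if $f(\sigma)=\sum_u\varphi_u(\sigma_u)$ and each $\varphi_u(\sigma_u)$ has mean zero, then
\[
\ip f{\cL^{-1}f}\le\gamma^{-1}\sum_u\norm{\varphi_u}^2 .
\]
\end{lemma}

\subsection{Proof of main theorem}

It remains to pass from additive functions to all functions. This is a local-to-global step for Poincar\'e inequalities of the kind used in~\cite{CFJMYZ25}, and it loses nothing.

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Given $F$, let $\varphi_u=\E[F\mid\sigma_u]-\E F$, $f=\sum_u\varphi_u$ and $S=\sum_u\norm{\varphi_u}^2$. Then $S=\ip fF$. By Cauchy--Schwarz and Lemma~\ref{lem:additive},
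\[
S^2\le\ip f{\cL^{-1}f}\,\cE(F)\le\gamma^{-1}S\,\cE(F),
\]
so $S\le\gamma^{-1}\cE(F)$. Applying Condition~\ref{cond:IH} to the instances with $u$ pinned gives
\[
\Var(F)=\E\,\Var(F\mid\sigma_u)+\norm{\varphi_u}^2\le\gamma^{-1}\sum_{v:\,v\ne u}\norm{D_vF}^2+\norm{\varphi_u}^2 .
\]
Summing over $u$, we get $n\Var(F)\le\gamma^{-1}(n-1)\cE(F)+S\le\gamma^{-1}n\,\cE(F)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $q\ge(1+\delta)\Delta$, then $q-\Delta\ge\delta q/2$, so $G$ with all lists equal to $[q]$ is a $(q,\delta q/2)$-instance. Since $\log(4/\delta)\le2\log(2/\delta)$, Theorem~\ref{thm:list} gives the spectral gap with $C=4C_1$. The mixing time follows from Proposition~\ref{prop:mixing} and $|\Omega|\le q^n$. For the last assertion take $c=C^{-1/2}$ and $\delta=2\exp(-c\sqrt{\log\Delta})$, so that $K_\delta=\Delta$.
\end{proof}

\section{Reservoirs and the hard-core model}\label{sec:hardcore}

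This section proves Theorem~\ref{thm:hardcore}. We use the reservoir to build a non-local chain that contracts the Hamming distance, and then compare that chain with single-site moves.

\begin{lemma}\label{lem:basic}
Suppose $\lambda$ has a $\delta$-reservoir. Then so does every $\lambda'$ with $0\le\lambda'\le\lambda$. Moreover $\sum_{u\in N[x]}\lambda_u\le1/\delta$ for every $x$.
\end{lemma}

\begin{proof}
For each $W$, sample $I\sim\nu_{\lambda_W}$ and thin it to $\lambda'_W$, with frozen set $B$. Distribute the weight $m(W)$ according to the law of $W'=W\setminus N[B]$. Given $W'$, the set $I\setminus B$ has law $\nu_{\lambda'_{W'}}$. The numbers $m_x$ do not increase, and \eqref{eq:thin} shows that the new weights form a $\delta$-reservoir for $\lambda'$.

For the second claim, note that under $\nu_{\lambda_W}$,
\[
\Prb[u\in I]=\lambda_u\one{u\in W}\Prb[I\cap N[u]=\emptyset]\ge\lambda_u\bigl(\one{u\in W}-\E|I\cap N[u]|\bigr).
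\]
Hence $\sum_Wm(W)\Prb[u\in I]\ge\delta\lambda_u$. The left side, summed over $u\in N[x]$, is at most $1$.
\end{proof}

It therefore suffices to treat $\lambda'=\lambda$. Fix a $\delta$-reservoir $m$ of total weight $|m|$. Give a triple $(W,I,J)$ the weight $m(W)\nu_{\lambda_W}(I)\nu_\lambda(J)$, and write $\int$ for the weighted sum over all triples.

Call a connected component $K$ of $G[I\sd J]$ \emph{swappable} if $K\subseteq W$ and $G[K]$ is a tree. \emph{Swapping} $K$ replaces $(I,J)$ by $(I\sd K,J\sd K)$. Both sets remain independent and the first remains inside $W$. The weight, the set $I\sd J$, and the family of swappable components are all unchanged.

\subsection{A coupling of correlated swaps}

Let $y=1-\delta/2$ and $p_s=y^s/s$ for $s\ge1$.

\begin{lemma}\label{lem:swap}
For all $f$,
\[
\delta\,\Var_{\nu_\lambda}(f)\le\int\sum_{K\text{ swappable}}p_{|K|}\bigl(f(J)-f(J\sd K)\bigr)^2 .
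\]
\end{lemma}

\begin{proof}
Consider the following transition from a state $J$:
\begin{itemize}
\item sample $W$ with probability $m(W)/|m|$, and then $I\sim\nu_{\lambda_W}$;
\item independently sample an integer $\ell\ge0$ with $\Prb[\ell\ge s]=p_s$ for all $s\ge1$;
\item move to $J\sd S_\ell$, where $S_\ell$ is the union of \emph{all} swappable components of size at most $\ell$.
\end{itemize}
For fixed $W$ and $\ell$, swapping these components is a weight-preserving involution on pairs $(I,J)$. So the chain is reversible with respect to $\nu_\lambda$.

Take two states $J$ and $J\cup\{x\}$ with $x\notin J$, and update both using the same $W$, $I$ and $\ell$. Let $d$ be the Hamming distance afterwards, averaged over $\ell$, and let $j=|I\cap N(x)|$. We claim that
\begin{equation}\label{eq:contract}
d\le1+j-y\,\one{x\in W}.
\end{equation}

If $x\in I$, then $\{x\}$ is a swappable component of $I\sd J$, and all other components are common to the two copies. The copies coalesce when $\ell\ge1$, so $d=1-y$ and \eqref{eq:contract} holds.

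Now let $x\notin I$. Let $K_1,\dots,K_r$ be the components of $I\sd J$ that contain a neighbour of $x$. Since $J\cap N(x)=\emptyset$, the set $I\sd J$ contains exactly $j$ neighbours of $x$, so $r\le j$. In the copy $J\cup\{x\}$ these components merge into $K=\{x\}\cup K_1\cup\dots\cup K_r$. All other components are common to the two copies. There are two cases.

\emph{Case 1: $K$ is swappable.} Then $x\in W$ and every $K_i$ is swappable. If $\ell\ge|K|$, all of $K_1,\dots,K_r$ are swapped in one copy and $K$ is swapped in the other, so the copies coalesce. If $\ell<|K|$, they differ on $x$ and on those $K_i$ with $|K_i|\le\ell$. Using $|K|=1+\sum_i|K_i|$,
\[
d=1-p_{|K|}+\sum_i|K_i|\bigl(p_{|K_i|}-p_{|K|}\bigr)=1-y^{|K|}+\sum_iy^{|K_i|}.
\]
As $1-y^{|K|}\le(1-y)+\sum_i(1-y^{|K_i|})$, we get $d\le1-y+r$.

\emph{Case 2: $K$ is not swappable.} Let $r'$ be the number of swappable $K_i$. Each contributes $|K_i|p_{|K_i|}\le1$, so $d\le1+r'$. This proves \eqref{eq:contract} if $x\notin W$. If $x\in W$, then either some $K_i$ is not swappable, or $x$ has two neighbours in the same $K_i$. In both situations $r'\le j-1$, and \eqref{eq:contract} holds again.

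Averaging \eqref{eq:contract} and using Definition~\ref{def:reservoir},
\[
|m|\,\E[d-1]\le(m_x-\delta)-y\,m_x\le-\delta/2 .
\]
Proposition~\ref{prop:coupling} now gives
\begin{equation}\label{eq:global}
\delta\,\Var_{\nu_\lambda}(f)\le\E_\ell\int\bigl(f(J)-f(J\sd S_\ell)\bigr)^2 .
\end{equation}

Finally, the swaps partition the triples into hypercubes of constant weight, with one coordinate for each swappable component. On such a cube, flipping a set $\mathcal{S}$ of coordinates multiplies the Fourier coefficient indexed by $\mathcal{A}$ by $(-1)^{|\mathcal{A}\cap\mathcal{S}|}$. Since $\one{|\mathcal{A}\cap\mathcal{S}|\text{ is odd}}\le|\mathcal{A}\cap\mathcal{S}|$, Parseval's identity yields
\[
\int\bigl(f(J)-f(J\sd S_\ell)\bigr)^2\le\int\sum_{K\text{ swappable},\ |K|\le\ell}\bigl(f(J)-f(J\sd K)\bigr)^2 .
\]
Substituting this into \eqref{eq:global} proves the lemma.
\end{proof}

The common threshold $\ell$ is essential in Case 1, where it lets one copy swap all the $K_i$ at the moment the other swaps $K$. The restriction to trees costs nothing in \eqref{eq:contract}, and is used next.

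\subsection{Comparison with single-site moves}

The following argument is a recursive form of the encoding technique of Jerrum and Sinclair~\cite{JS89}. For $s\ge0$ put
\[
\cD_s\triangleq\int\sum_{K\text{ swappable},\ |K|\le s}\bigl(f(J)-f(J\sd K)\bigr)^2 .
\]

\begin{lemma}\label{lem:compare}
For every integer $s\ge0$, we have $\cD_{2s+1}\le2(2s+1)\bigl(\cH_\lambda(f)+s\delta^{-1}\cD_s\bigr)$.
\end{lemma}

\begin{proof}
For each induced tree $K$ fix a \emph{centroid} $x=x(K)$, that is, a vertex such that all components $K_1,\dots,K_r$ of $K\setminus\{x\}$ have size at most $|K|/2$. List these components by their least vertices in a fixed order of $V$. Swapping $K$ moves $x$ between $I$ and $J$, and preserves both the weight and the summand. So $\cD_{2s+1}$ is twice the contribution of the terms with $x\in J$.

For such a term, let $(I_0,J_0)=(I,J\setminus\{x\})$. The sets $K_i$ are swappable components of $I_0\sd J_0$ of size at most $s$. Let $(I_i,J_i)$ be the pair obtained by swapping $K_1,\dots,K_i$. Then $J_r=J\sd K$ and $r+1\le2s+1$, so
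\[
\bigl(f(J)-f(J\sd K)\bigr)^2\le(2s+1)\Bigl[\bigl(f(J)-f(J\setminus\{x\})\bigr)^2+\sum_{i=1}^r\bigl(f(J_{i-1})-f(J_{i-1}\sd K_i)\bigr)^2\Bigr].
\]

Each $x\in J$ is the centroid of at most one swappable component, and only if $x\in W$. As $m_x\le1$, the first terms in the bracket contribute at most $\cH_\lambda(f)$ in total.

For the other terms, the weight of $(W,I,J)$ is $\lambda_x$ times that of $(W,I_{i-1},J_{i-1})$. Moreover, the tuple $(W,I_{i-1},J_{i-1},K_i,x)$ determines $(I,J,K,i)$. Indeed, $K_1,\dots,K_r$ are exactly the components of $I_{i-1}\sd J_{i-1}$ adjacent to $x$, so we can swap back those listed before $K_i$ and reinsert $x$. The vertex $x$ has a neighbour in $K_i$, and by Lemma~\ref{lem:basic} the vertices with this property have total fugacity at most $s/\delta$. So these terms contribute at most $s\delta^{-1}\cD_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardcore}]
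Starting from $\cD_0=0$, Lemma~\ref{lem:compare} and induction give
\[
\cD_{2^t-1}\le(2^{t+2}/\delta)^t\,\cH_\lambda(f)\qquad\text{for all }t\ge0 .
\]
If $2^{t-1}\le|K|<2^t$, then $p_{|K|}\le\exp(-\delta2^{t-2})$. Let $b=\lceil\log_2(2/\delta)\rceil$, so that $\delta\ge2^{1-b}$. By Lemma~\ref{lem:swap},
\[
\delta\,\Var_{\nu_\lambda}(f)\le\cH_\lambda(f)\sum_{t\ge1}\exp(-2^{t-b-1})\,2^{t(t+b+1)} .
\]
Each term with $t\le b$ is at most $2^{3b^2}$. The term with $t=b+i$, $i\ge1$, is at most $2^{4b^2}\cdot2^{4i^2}\exp(-2^{i-1})$. Hence the series is $2^{O(b^2)}$, and the theorem follows.
\end{proof}

\section{Analysis of hidden hard-core models}\label{sec:hidden}

We return to the $(q,k)$-instance and assume Condition~\ref{cond:IH}.

\subsection{Proof of Lemma~\ref{lem:apriori}}

Fix $v$, and use primes for objects associated with the instance in which $v$ is deleted. That instance has gap $\gamma$. Each $\xi\in\Omega'$ extends to $a_v(\xi)\in[k,q]$ colourings in $\Omega$.

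(a) Let $Q(F)$ be the sum of $(F(\sigma)-F(\tilde\sigma))^2$ over all \emph{moves}, meaning unordered pairs in $\Omega$ that differ at exactly one vertex. Then $Q(F)/q\le|\Omega|\,\cE(F)\le Q(F)$, and the same holds in the primed instance. For each $\xi\in\Omega'$ fix one extension $\hat\xi\in\Omega$, and put $F'(\xi)=F(\hat\xi)$. We choose the colour of $v$ in $\hat\xi$ to be the least available one.

Let $\{\xi_1,\xi_2\}$ be a move at $u$ in $\Omega'$. If $u\not\sim v$, then $\{\hat\xi_1,\hat\xi_2\}$ is a move in $\Omega$. If $u\sim v$, some colour is available at $v$ in both $\xi_1$ and $\xi_2$, because $k\ge2$. We then join $\hat\xi_1$ to $\hat\xi_2$ by recolouring $v$, $u$ and $v$ in turn. Among all these paths, a move at $u\ne v$ is used at most once, and a move at $v$ at most $q^2$ times. So $Q'(F')\le3q^2Q(F)$. Comparing $F(\sigma)$ with $F'(\sigma_{V\setminus\{v\}})$, and the latter with $\E'F'$, we obtain
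\[
|\Omega|\Var(F)\le2Q(F)+2q|\Omega'|\Var'(F')\le2Q(F)+2q\gamma^{-1}Q'(F')\le8q^4\gamma^{-1}|\Omega|\,\cE(F).
\]
By \eqref{eq:param}, $8q^4\gamma^{-1}\le q^5$.

(b) We follow the argument of Aida and Stroock~\cite{AS94}. Let $\bar a_v=\E'a_v$, $Y=a_v-\bar a_v$ and $\psi(\theta)=\E'\e^{\theta Y}$. The function $Y$ depends on at most $q$ vertices, and changes by at most $1$ when one of them is recoloured. Hence $\cE'(\e^{\theta Y/2})\le\frac14q\theta^2\psi(\theta)$, and the gap gives
\[
\psi(\theta)-\psi(\theta/2)^2\le\frac{q\theta^2}{4\gamma}\psi(\theta).
\]
Take $\theta=\pm\sqrt{\gamma/q}$ and iterate. Since $\psi(\theta/2^i)^{2^i}\to1$, we get $\psi(\theta)\le\prod_{i\ge0}(1-4^{-i-1})^{-2^i}\le2$. Therefore $\Prb'[|Y|>q^{3/4}]\le4\exp(-\sqrt\gamma\,q^{1/4})$. Under $\mu$, the law of $\sigma_{V\setminus\{v\}}$ has density at most $1/\delta$ with respect to $\mu'$. The claim follows from \eqref{eq:param}. \qed

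\subsection{The colour classes form a reservoir}

Fix a colour $c$. Sample $\sigma\sim\mu$ and let $I=\sigma^{-1}(c)$. Obtain $\tau$ from $\sigma$ by giving each $v\in I$, independently, a uniformly random colour from $A_v(\sigma)\setminus\{c\}$. Then $\tau$ is a proper colouring that does not use $c$, and $\sigma$ is recovered by painting $I$ with $c$. Define
\[
\lambda_v(\tau)\triangleq\frac{\one{c\in L(v)}}{|A_v(\tau)\setminus\{c\}|}.
\]

\begin{lemma}[\cite{Yan26}]\label{lem:hidden}
Conditional on $\tau$, the set $I$ has law $\nu_{\lambda(\tau)}$.
\end{lemma}

\begin{proof}
Let $I$ be any independent set of vertices whose lists contain $c$. Painting $I$ with $c$ turns $\tau$ into a proper colouring $\sigma$. The neighbours of each $v\in I$ are unaffected, so $A_v(\sigma)=A_v(\tau)$. Hence the pair $(\tau,I)$ has probability $|\Omega|^{-1}\prod_{v\in I}\lambda_v(\tau)$.
\end{proof}

Now define fugacities that depend on neither $c$ nor $\tau$:
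\[
\lambda^*_v\triangleq\frac1{\bar a_v+q^{3/4}} .
\]

\begin{lemma}\label{lem:reservoir}
The vector $\lambda^*$ has a $(\delta/2)$-reservoir.
\end{lemma}

\begin{proof}
For each colour $c$, sample $(\tau,I)$ as above and let $U_c=\{v:\lambda_v(\tau)\ge\lambda^*_v\}$. Thin $I$ to $\lambda^*_{U_c}$, with frozen set $B$, and put $W_c=U_c\setminus N[B]$. By Lemma~\ref{lem:hidden} and Proposition~\ref{prop:thin}, conditional on $W_c$ the set $I\setminus B$ is a hard-core sample with fugacities $\lambda^*_{W_c}$. Let
\[
m(W)=\frac1q\sum_c\Prb[W_c=W].
\]
Since $x\in W_c$ requires $c\in L(x)$, we have $m_x\le1$. By \eqref{eq:thin},
\[
m_x-\sum_Wm(W)\,\E_{I'\sim\nu_{\lambda^*_W}}|I'\cap N[x]|\ \ge\ \frac1q\sum_c\Bigl(\Prb[x\in U_c]-\E|\sigma^{-1}(c)\cap N[x]|\Bigr).
\]
Every vertex has exactly one colour, so the expectations on the right sum to $\deg(x)+1$. Also $A_x(\tau)\setminus\{c\}\subseteq A_x(\sigma)$, because $\tau$ keeps all colours of $\sigma$ other than $c$. So for $c\in L(x)$ we have $x\in U_c$ whenever $a_x(\sigma)\le\bar a_x+q^{3/4}$. By Lemma~\ref{lem:apriori}(b), the right side is at least $(|L(x)|-\deg(x)-2)/q\ge\delta/2$.
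\end{proof}

By Theorem~\ref{thm:hardcore}, every hard-core model with fugacities at most $\lambda^*$ satisfies the Poincar\'e inequality with constant $\kappa$.

\subsection{Expanding the square}

Fix $F$ and let $g_v=D_vF$. For $u\ne v$, let $r_{uv}$ be the orthogonal projection of $F$ onto $\ker P_u\cap\ker P_v$. We can then write
\begin{equation}\label{eq:decomp}
F=\alpha+\beta+r_{uv},\qquad P_v\alpha=\alpha,\qquad P_u\beta=\beta .
\end{equation}
If $u\not\sim v$, then $P_u$ and $P_v$ commute and $r_{uv}=D_ug_v$. For $u\sim v$, define the bilinear form
\[
\cB_{uv}(\phi,\psi)\triangleq\E\Bigl[\frac1{a_ua_v}\sum_{c\in A_u\cap A_v}\phi(\sigma^{u\gets c})\,\psi(\sigma^{v\gets c})\Bigr].
\]
Since $a_ua_v\ge k\sqrt{a_ua_v}$, Cauchy--Schwarz gives
\begin{equation}\label{eq:Buv}
|\cB_{uv}(\phi,\psi)|\le\norm\phi\norm\psi/k .
\end{equation}
Put
\[
M\triangleq\cE(F)=\sum_v\norm{g_v}^2,\qquad R\triangleq\sum_{u\ne v}\norm{r_{uv}}^2,\qquad H\triangleq\sum_{u\sim v}\cB_{uv}(g_u,g_v).
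\]

\begin{lemma}\label{lem:expand}
We have $\norm{\cL F}^2=M+R+H+O(\delta^{-1}k^{-1/2})(M+R)$. Moreover, $R\le2\norm{\cL F}^2+2M/\delta$.
\end{lemma}

\begin{proof}
We expand $\norm{\cL F}^2=M+\sum_{u\ne v}\ip{g_u}{g_v}$. A non-adjacent pair contributes exactly $\norm{r_{uv}}^2$. For $u\sim v$, use \eqref{eq:decomp} and let $\phi=D_u\alpha$ and $\psi=D_v\beta$. Then $g_u=\phi+r_{uv}$ and $g_v=\psi+r_{uv}$, and both $\phi$ and $\psi$ are orthogonal to $r_{uv}$. So $\ip{g_u}{g_v}=\ip\phi\psi+\norm{r_{uv}}^2$. We claim that
\begin{equation}\label{eq:edge}
\ip\phi\psi=\cB_{uv}(\phi,\psi)+O(k^{-2})\norm\phi\norm\psi .
\end{equation}

By Cauchy--Schwarz it suffices to prove this conditionally on the colours outside $\{u,v\}$. Then $(\sigma_u,\sigma_v)$ is uniform over the pairs $(a,b)\in S\times S'$ with $a\ne b$, for sets of sizes $s,s'\ge k+1$. There are $n_0=ss'(1-O(1/k))$ such pairs. Now $\alpha$ is a function of $a$ and $\beta$ is a function of $b$. Adding constants, assume that $\sum_{c\in S}\alpha(c)=\sum_{c\in S'}\beta(c)=0$, and extend both by zero to all other colours. Then
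\[
\phi(a,b)=\alpha(a)+\frac{\alpha(b)}{s-1},\qquad\psi(a,b)=\beta(b)+\frac{\beta(a)}{s'-1}.
\]
Let $|\cdot|$ be the Euclidean norm over colours. We have $\norm{\alpha(a)}^2=(1+O(1/k))|\alpha|^2/s$, and the second summand of $\phi$ has norm $O(|\alpha|/(k\sqrt s))$. Hence $|\alpha|=O(\sqrt s\,\norm\phi)$ and $\norm{\phi-\alpha(a)}=O(\norm\phi/k)$. The same estimates hold for $\beta$ and $\psi$.

Let $z=\sum_c\alpha(c)\beta(c)$. Summing the four products in $\phi\psi$ over $a\ne b$ gives
\[
\ip\phi\psi=\frac1{n_0}\Bigl(-z+z+z+\sum_{\substack{c,c'\in S\cap S'\\c\ne c'}}\frac{\alpha(c)\beta(c')}{(s-1)(s'-1)}\Bigr)=\frac z{ss'}+O\Bigl(\frac{|\alpha||\beta|}{kss'}\Bigr).
\]
On the other hand, $A_u\cap A_v=(S\cap S')\setminus\{a,b\}$, so
\[
\cB_{uv}(\alpha,\beta)=\sum_c\alpha(c)\beta(c)\,\E\Bigl[\frac{\one{c\notin\{a,b\}}}{a_ua_v}\Bigr]=\frac z{ss'}+O\Bigl(\frac{|\alpha||\beta|}{kss'}\Bigr).
\]
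Both errors are $O(k^{-2})\norm\phi\norm\psi$. So is $\cB_{uv}(\phi,\psi)-\cB_{uv}(\alpha,\beta)$, by the conditional form of \eqref{eq:Buv}. This proves \eqref{eq:edge}.

Using \eqref{eq:Buv} once more to replace $\phi,\psi$ by $g_u,g_v$, we obtain
\[
\ip{g_u}{g_v}=\norm{r_{uv}}^2+\cB_{uv}(g_u,g_v)+O\Bigl(\frac{\norm{g_u}\norm{g_v}}{k^2}+\frac{\norm{r_{uv}}(\norm{g_u}+\norm{g_v})}k\Bigr).
\]
All degrees are at most $q=k/\delta$, so these errors sum to $O(M/(\delta k)+\sqrt{RM/(\delta k)})$. This proves the first assertion. The second follows from it, because $|H|\le M/\delta$ by \eqref{eq:Buv}, and $\delta^{-1}k^{-1/2}$ is small by \eqref{eq:param}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:defect}}

We apply Proposition~\ref{prop:bochner} to each colour class, and show that its three terms add up to approximately $M$, $H$ and at most $R$.

\subsubsection{The test function}

Fix a colour $c$ and sample $(\tau,I)$ as before. Thin $I$ to the fugacities $\lambda'_v=\min\{\lambda_v(\tau),\lambda^*_v\}$, with frozen set $B$. Let $\omega=(\tau,B)$ and $J=I\setminus B$. Conditional on $\omega$, the set $J$ is a hard-core sample with fugacities $\zeta=\lambda'_{V\setminus N[B]}\le\lambda^*$, and $\sigma$ is a function of $J$. A vertex $v$ is free in $J$ exactly when $c\in A_v(\sigma)\setminus\{\sigma_v\}$. In that case, adding $v$ to $J$ turns $\sigma$ into $\sigma^{v\gets c}$, and
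\begin{equation}\label{eq:zeta}
\zeta_v=\min\Bigl\{\frac1{a_v(\sigma)-1},\ \frac1{\bar a_v+q^{3/4}}\Bigr\}.
\end{equation}
For each $\omega$, and each $v$ with $\zeta_v>0$, let $b_v=\E[g_v(\sigma)\mid\omega,\ v\text{ is free}]$. Define
\[
\Phi(J)\triangleq F(\sigma)+\sum_{v\in J}b_v .
\]
For free $v$ we then have
\[
\nabla_v\Phi=h_{v,c}-e_{v,c},\qquad\text{where}\quad h_{v,c}\triangleq g_v(\sigma^{v\gets c}),\quad e_{v,c}\triangleq g_v(\sigma)-b_v .
\]
We use the same formula for $h_{v,c}$ when $c=\sigma_v$. For free $v$ put
\[
w_{v,c}=a_v\zeta_v,\qquad X_{v,c}=\sqrt{w_{v,c}}\,\nabla_v\Phi,\qquad Y_{v,c}=w_{v,c}\nabla_v\Phi .
\]
If $v$ is not free, set $e_{v,c}=X_{v,c}=Y_{v,c}=0$. For arrays of random variables such as these, define
\[
\anorm X^2\triangleq\sum_{v,c}\E\Bigl[\frac{\one{c\in A_v}}{a_v}X_{v,c}^2\Bigr],\qquad
\cB(X,Y)\triangleq\sum_{u\sim v}\sum_c\E\Bigl[\frac{\one{c\in A_u\cap A_v}}{a_ua_v}X_{u,c}Y_{v,c}\Bigr],
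\]
where each expectation is over the probability space of the colour $c$. In every one of these spaces $\sigma$ has law $\mu$. Hence $\anorm h^2=M$ and $\cB(h,h)=H$. As in \eqref{eq:Buv}, $|\cB(X,Y)|\le\delta^{-1}\anorm X\anorm Y$ for any two arrays.

Apply Proposition~\ref{prop:bochner} to $\Phi$, average over $\omega$, and sum over $c$. Since $\zeta_v\le2/k$ for free $v$, we get
\begin{equation}\label{eq:summed}
\kappa\anorm X^2\le(1+2/k)\anorm X^2+\cB(Y,Y)+\Theta,
\end{equation}
where
\[
\Theta\triangleq\sum_c\E\sum_{\substack{u\ne v,\ u\not\sim v\\u,v\text{ free}}}\zeta_u\zeta_v(\nabla_u\nabla_v\Phi)^2 .
\]

\subsubsection{The second differences}

Fix distinct non-adjacent $u,v$, and write $r(a,b)$ for the value of $r_{uv}$ when $u,v$ are recoloured $a,b$. The second difference annihilates the sum $\sum_{v\in J}b_v$, and also the terms $\alpha,\beta$ in \eqref{eq:decomp}. So
\[
\nabla_u\nabla_v\Phi=r(c,c)-r(c,\sigma_v)-r(\sigma_u,c)+r(\sigma_u,\sigma_v).
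\]
By \eqref{eq:zeta}, $\zeta_u\zeta_v\le(1+2/k)^2/(a_ua_v)$. Consider the mean squares of the four terms with respect to $\E\sum_{c\in A_u\cap A_v}(a_ua_v)^{-1}$. Given the other colours, $(\sigma_u,\sigma_v)$ is uniform on $A_u\times A_v$. So the first term has mean square at most $\norm{r_{uv}}^2$, and each of the others at most $\norm{r_{uv}}^2/k$. By the triangle inequality,
\begin{equation}\label{eq:Theta}
\Theta\le(1+2/k)^2(1+3/\sqrt k)^2R=(1+O(k^{-1/2}))R .
\end{equation}

\subsubsection{The first differences}

Conditional on $\omega$ and on $v$ being free, $J$ is a hard-core sample with fugacities $\zeta_{V\setminus N[v]}\le\lambda^*$. Apply its Poincar\'e inequality to $g_v$, use $\zeta_u\le2/a_u$, and sum over $c$. This gives
\[
\sum_c\E\,e_{v,c}^2\le\frac2\kappa\sum_{u\notin N[v]}\E\Bigl[\frac1{a_u}\sum_{c\in A_u}\bigl(g_v(\sigma^{u\gets c})-g_v(\sigma)\bigr)^2\Bigr]=\frac4\kappa\sum_{u\notin N[v]}\norm{r_{uv}}^2 .
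\]
Hence $\anorm e^2\le4R/(\kappa k)$.

Next let $\eta=q^{-0.24}$. By \eqref{eq:zeta}, $0\le w_{v,c}\le1+2/k$. If moreover $a_v\ge\bar a_v-q^{3/4}$, then $|w_{v,c}-1|\le2q^{3/4}/k\le2\eta$. By Lemma~\ref{lem:apriori}(b), this condition fails with probability at most $\exp(-q^{1/5})$, and on that event we use $|h_{v,c}|\le\osc_v(F)$. Finally, the entries of $h$ with $c=\sigma_v$, where $X$ and $Y$ vanish, contribute at most $M/k$ to $\anorm h^2$. Altogether,
\[
\anorm{X-h}^2+\anorm{Y-h}^2=O\Bigl(\frac Mk+\eta^2M+\frac R{\kappa k}+\exp(-q^{1/5})\Osc(F)\Bigr)=O(\eta^2\cN),
\]
where $\cN\triangleq M+R+q\exp(-q^{1/5})\Osc(F)$. It follows that
\begin{equation}\label{eq:XY}
\anorm X^2=M+O(\eta\cN),\qquad\cB(Y,Y)=H+O(\eta\cN/\delta).
\end{equation}

\subsubsection{Conclusion}

Insert \eqref{eq:Theta} and \eqref{eq:XY} into \eqref{eq:summed}, and apply Lemma~\ref{lem:expand}:
\[
\kappa M\le M+H+R+O(\eta\cN/\delta)\le\norm{\cL F}^2+O(\eta\cN/\delta).
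\]
Using the bound on $R$ from the same lemma, this becomes
\[
\bigl(\kappa-O(\eta/\delta^2)\bigr)M\le\bigl(1+O(\eta/\delta)\bigr)\norm{\cL F}^2+O(q)\exp(-q^{1/5})\Osc(F).
\]
By \eqref{eq:param}, $\eta/\delta^2\le q^{-0.21}\kappa$. Since $q$ is large, Lemma~\ref{lem:defect} follows. \qed

\section{Removing the defect}\label{sec:additive}

In this section we prove Lemma~\ref{lem:additive}. We first bound how fast oscillations can grow under the dynamics.

\begin{lemma}\label{lem:propagate}
Let $f=\sum_u\varphi_u(\sigma_u)$ with $\E\varphi_u=0$ for all $u$ and $\sum_u\norm{\varphi_u}^2=1$. For all $s\ge0$,
\[
\Osc(\e^{-s\cL}f)\le2q\exp\bigl((2s+2)/\delta\bigr).
\]
\end{lemma}

\begin{proof}
Extend $f$, the operators $P_v$ and the quantities $\osc_v$ to all of $\prod_vL(v)$, using the same formulas. The dynamics never leaves $\Omega$, so it suffices to bound the oscillations of the extension.

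Let $T=\frac1n\sum_uP_u$, and consider two assignments that differ only at $v$. An update at $u$ can be coupled so that $u$ receives the same colour in both, except with probability at most $1/k$ when $u\sim v$. Hence, for every $F$,
\[
\osc_v(TF)\le\osc_v(F)+\frac1{nk}\sum_{u\in N(v)}\osc_u(F).
\]
The adjacency matrix has operator norm at most $q$, so $\Osc(TF)^{1/2}\le(1+\frac1{n\delta})\Osc(F)^{1/2}$. Since $\Osc^{1/2}$ is a seminorm and $\e^{-s\cL}=\e^{-sn}\sum_j(snT)^j/j!$, we get $\Osc(\e^{-s\cL}f)\le\e^{2s/\delta}\Osc(f)$.

It remains to bound $\Osc(f)$. Given all other colours, a vertex takes a prescribed colour with probability at most $1/k$. So a colour $c\in L(u)$ is available at $u$ with probability at least $(1-1/k)^q\ge\e^{-2/\delta}$, and $\Prb[\sigma_u=c]\ge\e^{-2/\delta}/q$. Thus $\osc_u(f)^2\le2q\,\e^{2/\delta}\norm{\varphi_u}^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
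Normalise so that $\sum_u\norm{\varphi_u}^2=1$. Then $\cE(f)=\sum_u\norm{D_u\varphi_u}^2\le1$. Let $(\chi_i)$ be an orthonormal eigenbasis of $\cL$ on the functions of mean zero, with eigenvalues $z_i$. Let $\vartheta$ be the measure with mass $z_i\ip f{\chi_i}^2$ at $z_i$. Its total mass is $\cE(f)\le1$, and it is supported on $[q^{-5},\infty)$ by Lemma~\ref{lem:apriori}(a). Also $\ip f{\cL^{-1}f}=\int z^{-2}\,d\vartheta(z)$.

Put $\gamma_0=\kappa/2$ and $s=20\gamma_0^{-1}\log q$, so that $\e^{-s\gamma_0}=q^{-20}$. Let $F=\e^{-s\cL}f$. By Lemma~\ref{lem:propagate} and \eqref{eq:param}, $\Osc(F)\le\exp(q^{0.03})$. Lemma~\ref{lem:defect} therefore gives
\[
\int(\gamma_0-z)\,\e^{-2sz}\,d\vartheta(z)=\gamma_0\cE(F)-\norm{\cL F}^2\le\exp(-q^{1/6}+q^{0.03})\le q^{-50}.
\]
The integrand is at least $\frac12\gamma_0q^{-20}$ for $z\le\gamma_0/2$, and at least $-\e^{-2s\gamma_0}/(2s)\ge-\gamma_0q^{-40}$ for all $z\ge0$. Consequently
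\[
\vartheta\bigl([0,\gamma_0/2]\bigr)\le\frac{2q^{20}}{\gamma_0}\bigl(q^{-50}+\gamma_0q^{-40}\bigr)\le q^{-10}.
\]
Splitting the integral at $\gamma_0/2$, we conclude that
\[
\ip f{\cL^{-1}f}\le\frac4{\gamma_0^2}+q^{10}\cdot q^{-10}\le\frac5{\gamma_0^2}=\frac1\gamma .\qedhere
\]
\end{proof}

\section{Tightness and the remaining gap}\label{sec:tight}

The leading constant in Theorem~\ref{thm:main} is optimal. With $q=\Delta+1$ the dynamics cannot move on the clique $K_{\Delta+1}$. For even $q$ with $4\le q<\Delta$, there is no FPRAS for counting colourings unless $\mathsf{NP}=\mathsf{RP}$~\cite{GSV15}. The condition in Corollary~\ref{cor:density} also matches the tree threshold asymptotically. At the critical fugacity of the $\Delta$-regular tree each vertex is occupied with probability $1/\Delta$, so a closed neighbourhood contains $1+1/\Delta$ occupied vertices on average.

The conjecture that $\Delta+2$ colours suffice remains open, and our proof falls short of it in two places. First, Lemma~\ref{lem:compare} loses a polynomial factor at each of logarithmically many scales. This is why $\kappa(\delta)$ is only quasi-polynomial in $\delta$. The rest of the proof uses $\kappa$ only through \eqref{eq:param}, so a bound $\kappa(\delta)\ge(\delta/2)^{O(1)}$ in Theorem~\ref{thm:hardcore} would give rapid mixing for $q\ge\Delta+\Delta^{1-c}$ and large $\Delta$. Second, Section~\ref{sec:hidden} replaces the number of available colours by a constant, which requires its fluctuations to be much smaller than $q-\Delta$. Reaching $q=\Delta+O(1)$ would need an argument that avoids this approximation.

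\begin{thebibliography}{CDMPP19}

\bibitem[AJKPV24]{AJKPV24}
Nima Anari, Vishesh Jain, Frederic Koehler, Huy Tuan Pham, and Thuy-Duong Vuong.
Universality of spectral independence with applications to fast mixing in spin glasses.
In \emph{SODA}, 2024.

\bibitem[ALO20]{ALO20}
Nima Anari, Kuikui Liu, and Shayan Oveis Gharan.
Spectral independence in high-dimensional expanders and applications to the hardcore model.
In \emph{FOCS}, 2020.

\bibitem[AS94]{AS94}
Shigeki Aida and Daniel Stroock.
Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities.
\emph{Math. Res. Lett.}, 1:75--86, 1994.

\bibitem[BCDP06]{BCDP06}
Anne-Severine Boudou, Pietro Caputo, Paolo Dai Pra, and Gustavo Posta.
Spectral gap estimates for interacting particle systems via a Bochner-type identity.
\emph{J. Funct. Anal.}, 232:222--258, 2006.

\bibitem[BD97]{BD97}
Russ Bubley and Martin Dyer.
Path coupling: A technique for proving rapid mixing in Markov chains.
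In \emph{FOCS}, pages 223--231, 1997.

\bibitem[BS94]{BS94}
Jacob van den Berg and Jeffrey E. Steif.
Percolation and the hard-core lattice gas model.
\emph{Stochastic Process. Appl.}, 49:179--197, 1994.

\bibitem[CDMPP19]{CDMPP19}
Sitan Chen, Michelle Delcourt, Ankur Moitra, Guillem Perarnau, and Luke Postle.
Improved bounds for randomly sampling colorings via linear programming.
In \emph{SODA}, pages 2216--2234, 2019.

\bibitem[CF24]{CF25}
Xiaoyu Chen and Weiming Feng.
Rapid mixing via coupling independence for spin systems with unbounded degree.
arXiv:2407.04672, 2024.

\bibitem[CFJ$^+$25]{CFJMYZ25}
Xiaoyu Chen, Weiming Feng, Zhe Ju, Tianshun Miao, Yitong Yin, and Xinyuan Zhang.
Faster mixing of the Jerrum--Sinclair chain.
In \emph{FOCS}, 2025.

\bibitem[CFYZ21]{CFYZ21}
Xiaoyu Chen, Weiming Feng, Yitong Yin, and Xinyuan Zhang.
Rapid mixing of Glauber dynamics via spectral independence for all degrees.
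In \emph{FOCS}, 2021.

\bibitem[CG\v{S}V21]{CGSV21}
Zongchen Chen, Andreas Galanis, Daniel \v{S}tefankovi\v{c}, and Eric Vigoda.
Rapid mixing for colorings via spectral independence.
In \emph{SODA}, 2021. arXiv:2007.08058.

\bibitem[CL26]{CL26}
Xiaoyu Chen and Kuikui Liu.
A spectral local-to-global principle for spin systems on graphs with girth at least five.
arXiv:2608.25491, 2026.

\bibitem[CLMM23]{CLMM23}
Zongchen Chen, Kuikui Liu, Nitya Mani, and Ankur Moitra.
Strong spatial mixing for colorings on trees and its algorithmic applications.
In \emph{FOCS}, 2023.

\bibitem[CLV21]{CLV21}
Zongchen Chen, Kuikui Liu, and Eric Vigoda.
Optimal mixing of Glauber dynamics: Entropy factorization via high-dimensional expansion.
In \emph{STOC}, 2021. arXiv:2011.02075.

\bibitem[CV25]{CV25}
Charlie Carlson and Eric Vigoda.
Flip dynamics for sampling colorings: Improving $(11/6-\varepsilon)$ using a simple metric.
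In \emph{SODA}, 2025.

\bibitem[FGYZ20]{FGYZ20}
Weiming Feng, Heng Guo, Yitong Yin, and Chihao Zhang.
Rapid mixing from spectral independence beyond the Boolean domain.
arXiv:2007.08091, 2020.

\bibitem[G\v{S}V15]{GSV15}
Andreas Galanis, Daniel \v{S}tefankovi\v{c}, and Eric Vigoda.
Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region.
\emph{J. ACM}, 62(6), 2015.

\bibitem[Haq26]{Haq26}
Alireza Haqi.
Sampling line-graph colorings with constant extra colors.
arXiv:2609.27440, 2026.

\bibitem[Jer95]{Jer95}
Mark Jerrum.
A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph.
\emph{Random Struct. Algorithms}, 7(2):157--165, 1995.

\bibitem[JMV26]{JMV26}
Vishesh Jain, Clayton Mizgerd, and Eric Vigoda.
Sampling colorings close to the maximum degree: Non-Markovian coupling and local uniformity.
arXiv:2604.11938, 2026.

\bibitem[JS89]{JS89}
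Mark Jerrum and Alistair Sinclair.
Approximating the permanent.
\emph{SIAM J. Comput.}, 18(6):1149--1178, 1989.

\bibitem[LO26]{LO26}
Anqi Li and Shayan Oveis Gharan.
Local-to-global theorems based on cones with applications to graph coloring.
arXiv:2610.37721, 2026.

\bibitem[LP17]{LP17}
David A. Levin and Yuval Peres.
\emph{Markov Chains and Mixing Times}. Second edition, American Mathematical Society, 2017.

\bibitem[SS97]{SS97}
Jes\'us Salas and Alan D. Sokal.
Absence of phase transition for antiferromagnetic Potts models via the Dobrushin uniqueness theorem.
\emph{J. Stat. Phys.}, 86:551--579, 1997.

\bibitem[Vig00]{Vig00}
Eric Vigoda.
Improved bounds for sampling colorings.
\emph{J. Math. Phys.}, 41(3):1555--1569, 2000.

\bibitem[Wei06]{Wei06}
Dror Weitz.
Counting independent sets up to the tree threshold.
In \emph{STOC}, pages 140--149, 2006.

\bibitem[WZZ24]{WZZ24}
Yulin Wang, Chihao Zhang, and Zihan Zhang.
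Sampling proper colorings on line graphs using $(1+o(1))\Delta$ colors.
In \emph{STOC}, 2024.

\bibitem[Yan26]{Yan26}
Xiongxin Yang.
Glauber dynamics for sampling colorings: Rapid mixing above $(1+1/\e)\Delta$ via hidden hard-core models.
arXiv:2611.04699, 2026.

\end{thebibliography}

\end{document}
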